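\documentclass[a4paper,10pt,leqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[The Farrell--Jones conjecture with linear control]
{The Farrell--Jones conjecture with linear control for lattices in virtually connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathbb O}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
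\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
The $K$- and $L$-theoretic Farrell--Jones conjecture with coefficients is shown to hold with linear control for lattices, and for all other discrete subgroups, in virtually connected Lie groups. Control may be measured in any invariant metric, and the result is uniform over all Lie groups of bounded dimension.
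\end{abstract}

\maketitle

\section*{Introduction}

\noindent According to the Farrell--Jones conjecture \cite{FJ93}, the algebraic $K$- and $L$-theory of a group ring can be assembled from the virtually cyclic subgroups. Building on \cite{BFL,BLRR,Rue}, Kammeyer, L\"uck and R\"uping \cite{KLR} proved this, with coefficients and finite wreath products, for every lattice in a \emph{virtually connected} Lie group, that is, one with finitely many components.

Their theorem is qualitative. For a torsionfree lattice $\Gamma$ it implies that an invertible matrix over $\Z\Gamma$ is stably a product of elementary matrices and a trivial unit. It does not say how long the group elements in these factors are. We prove a form of the conjecture in which lengths may grow by a constant factor only.

Let $\EE$ be nonconnective $K$-theory $\KK$ or quadratic $L$-theory $\LL$ with decoration $\langle-\infty\rangle$. In the second case all coefficient categories carry involutions. Let a group $\Gamma$ act on an additive category $\cA$, on a set $T$, and by isometries on a nonempty pseudometric space $Y$. The objects of the additive category $\cA(Y,T)$ are finite formal sums of triples $(y,t,a)$ with $y\in Y$, $t\in T$ and $a\in\cA$. A morphism $(y,t,a)\to(y',t',a')$ is a finite sum $\sum\varphi_g\,g$ with $gt=t'$ and $\varphi_g\colon ga\to a'$. It has \emph{propagation} at most $r$ if $d(gy,y')\le r$ whenever $\varphi_g\ne0$. Matrices of morphisms are measured entrywise. If $T=\coprod_V\Gamma/V$, with $V$ running through the virtually cyclic subgroups, then the simplicial set $T^{\bullet+1}$ is a classifying space for this family, and
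\begin{equation}\label{eq:classical}
|\EE\,\cA(Y,T^{\bullet+1})|\longrightarrow\EE\,\cA(Y,\pt)
\end{equation}
is the Farrell--Jones assembly map with coefficients \cite{BR}. So far $Y$ plays no role.

Now take a sequence $(\Gamma_n,Y_n,\cA_n)$ of such data and \emph{scales} $r_n>0$. For a sequence $T=(T_n)$ of $\Gamma_n$-sets define $\cB(T)$ as follows. An object is a sequence of objects of the categories $\cA_n(Y_n,T_n)$. A morphism is a sequence of morphisms whose $n$-th term has propagation at most $Cr_n$, for some $C$ independent of $n$. Two morphisms are identified if they agree for almost all $n$.

\begin{theorem}[Assembly with linear control]\label{thm:main}
Let $\Gamma_n$ be lattices, or arbitrary discrete subgroups, in virtually connected Lie groups of bounded dimension. Put $T_n=\coprod_V\Gamma_n/V$ with $V$ virtually cyclic. Then for all $Y_n$, $\cA_n$ and $r_n$ the map
\[
|\EE\,\cB(T^{\bullet+1})|\longrightarrow\EE\,\cB(\pt)
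\]
is an equivalence, both for $\EE=\KK$ and for $\EE=\LL$.
\end{theorem}

\noindent A constant sequence with $Y_n=\pt$ gives back the main theorem of \cite{KLR}, see Remark~\ref{rem:classical}. Theorem~\ref{thm:main} is not a formal consequence of the conjecture for the groups $\Gamma_n$. Without the bound on the dimension it fails for free abelian groups, see Remark~\ref{rem:sharp}.

For torsionfree groups, regular rings and $\mathrm{CAT}(0)$ control spaces, Theorem~\ref{thm:forget} will show that forgetting control is an isomorphism in all degrees. Here is what this means for $K_1$. Given $y_1,\dots,y_k\in Y$, a $k\times k$ matrix over $\Z\Gamma$ has propagation at most $r$ if $d(y_i,gy_j)\le r$ for every $g$ occurring in the entry $(i,j)$. Call it \emph{block elementary} if it has the form $\left(\begin{smallmatrix}I&*\\0&I\end{smallmatrix}\right)$ after renumbering the indices. Call it \emph{monomial} if it is a permutation matrix times a diagonal matrix with entries in $\pm\Gamma$.

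\begin{corollary}[Linear vanishing of Whitehead torsion]\label{cor:matrices}
For every $m$ there is an integer $C$ with the following property. Let $\Gamma$ be a torsionfree discrete subgroup of a virtually connected Lie group of dimension at most $m$, acting isometrically on a $\mathrm{CAT}(0)$ space $Y$. Let $r>0$, and let $u\in\GL_k(\Z\Gamma)$ and $u^{-1}$ have propagation at most $r$ with respect to $y_1,\dots,y_k\in Y$. Then one can add points $y_{k+1},\dots,y_{k+l}$ and write
\[
u\oplus I_l=e_0e_1\cdots e_C,
\]
where $e_0$ is monomial, $e_1,\dots,e_C$ are block elementary, and all factors have propagation at most $Cr$.

In particular, let $\Gamma$ be a torsionfree cocompact lattice in a connected semisimple Lie group with finite center, with a fixed word metric. There is $C'$ such that, whenever the entries of $u^{\pm1}$ are supported in the ball of radius $r\ge1$, the factors can be chosen with entries supported in the ball of radius $C'r$.
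\end{corollary}

\noindent The constants depend neither on the size of $u$ nor on its coefficients. The linear order is optimal, because propagation is subadditive under products.

The vanishing of the Whitehead group for torsionfree discrete linear groups goes back to Farrell and Jones \cite{FJ98}. Quantitative assembly maps, and the use of sequences to study them, appear in operator $K$-theory in the work of Oyono-Oyono and Yu \cite{OY}. Our proof does not assume the Farrell--Jones conjecture for any group, but it borrows several known ideas. The plan of a transfer followed by a contraction is due to Farrell and Jones. Proposition~\ref{prop:cover} is a uniform version of the long thin covers of \cite{BLR,KR,Bar}. Polycyclic groups are treated by the Farrell--Hsiang method, as in \cite{BFL}. The $L$-theoretic transfer uses the multiplicative hyperbolic form of Bartels and L\"uck \cite{BL}. The cutting argument in Lemma~\ref{lem:vanish} is modeled on \cite{GWY}. For categorical transfers, and for sheaves in connection with assembly, compare \cite{BKW,MN}.

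\section{The input from $K$- and $L$-theory}

\noindent We regard a small dg category over $\Z$ as a presentation of the idempotent complete stable $\infty$-category which it generates. The functor $\EE$, Verdier quotients and the word ``generate'' refer to the latter. In the case of $\LL$, categories carry a duality, functors and subcategories respect it, and we use the quadratic Poincar\'e structure. For a group $\Gamma$ let $\Sw(\Gamma)$ be the Grothendieck group of the abelian category of $\Z\Gamma$-modules which are finitely generated over $\Z$. A finite group is \emph{hyperelementary} if it has a cyclic normal subgroup of prime power index.

\begin{theorem}[Properties of $K$- and $L$-theory]\label{thm:input}
On additive categories, $\KK$ and $\LL$ are the classical functors. Moreover:
\begin{enumerate}
\item\label{it:colim} $\EE$ commutes with finite products and filtered colimits.
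\item\label{it:loc} For a full subcategory $\cC'\subset\cC$ there is a natural cofiber sequence $\EE\,\cC'\to\EE\,\cC\to\EE(\cC/\cC')$.
\item\label{it:sod} Let $\cC$ be generated by full subcategories $\cC_1,\cC_2$ such that all mapping complexes from $\cC_1$ to $\cC_2$ are acyclic. Then $\KK\,\cC\simeq\KK\,\cC_1\oplus\KK\,\cC_2$. If a duality on $\cC$ exchanges $\cC_1$ and $\cC_2$, then $\LL\,\cC\simeq0$.
\item\label{it:prod} $\KK$ commutes with arbitrary products of exact categories.
\item\label{it:swan} For a finite group $\Phi$ the class $[\Z]\in\Sw(\Phi)$ is a sum of classes induced from hyperelementary subgroups.
\end{enumerate}
\end{theorem}

\begin{proof}
For the comparison with the classical functors and for \eqref{it:colim}--\eqref{it:sod} see \cite{BGT,Sch} in $K$-theory and \cite{CDH} in $L$-theory. Assertion~\eqref{it:prod} is \cite[Theorem~1.2]{KW}, and \eqref{it:swan} is Swan's induction theorem \cite{Swan}.
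\end{proof}

We will compute Verdier quotients by the usual formula. Let $X\to X_\lambda$ be a filtered system under $X\in\cC$. Suppose that the fibers of these maps lie in the subcategory generated by $\cC'$, and that $\colim\hom(X',X_\lambda)\simeq0$ for all $X'\in\cC'$. Then
\begin{equation}\label{eq:quotient}
\hom_{\cC/\cC'}(-,X)\simeq\colim_\lambda\hom_{\cC}(-,X_\lambda).
\end{equation}

For a compact semialgebraic set $Z$ let $\Cons(Z)$ be the derived dg category of bounded complexes of sheaves of abelian groups whose cohomology is semialgebraically constructible with finitely generated stalks. All sheaf operations are derived, and supports are closed. We use triangulations and the standard facts on these categories \cite{KS,Schu}. Verdier duality $\DD$ is the duality associated with the symmetric bilinear functor $(F,F')\mapsto\RG(Z;F\otimes F')^\vee$. This description makes it natural under semialgebraic homeomorphisms, and makes $\RG\colon\Cons(Z)\to\Perf(\Z)$ a duality preserving functor.

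\section{Some preliminaries about discrete subgroups of Lie groups}

\noindent The geometric core of the proof is the following statement. Its point is that $U'$ does not depend on $H$.

\begin{proposition}\label{prop:cover}
Let $G$ be a Lie group of dimension $d$. Let $E\subset G$ be compact with $1\in E=E^{-1}$, and suppose $E^3\subset\Delta E$ for a finite set $\Delta$. For every neighborhood $U$ of $1$ there is an open neighborhood $U'$ of $1$ with the following property. For every discrete subgroup $H\subset G$ there are an $H$-set $\Lambda$ and an $H$-map $\mu\colon G\to\Lambda$ such that for all $x\in G$
\begin{enumerate}
\item the set $\mu(xU'E)$ has at most $|\Delta|(d+1)$ elements;
\item the stabilizer of $\mu(x)$ lies in the group generated by $H\cap xE^{10}Ux^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $G$ a left invariant Riemannian distance, truncated at $1$, and give $\Omega=H\backslash G$ the quotient metric $\rho$. Let $B$ be the closed ball of radius $3\varepsilon<1$ about $1$ and put $Q=BE^3B^2E^3B$. Choose $\varepsilon$ so small that
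\begin{equation}\label{eq:eps}
E^2B\,Q\,BE^2\subset E^{10}U .
\end{equation}
Choose a maximal $\varepsilon$-separated subset of $\Omega$ and call its elements \emph{centers}. For compact $K\subset G$, the right translations of $\Omega$ by elements of $K$ are uniformly Lipschitz, and the number of centers in any set $xK$ is bounded. Neither bound depends on $H$. Hence we can color the centers by $1,\dots,M$, with $M$ independent of $H$, such that distinct centers $c,c'$ with $c'\in cBE^2B$ get different colors. In particular the centers in any set $xEB$ have distinct colors.

\emph{Step 1: a cover.} We will fix numbers $\varepsilon=s_1>\dots>s_M>0$ below. Put $\delta=s_M/2$. For each center $c$ of color $j$ take a parameter $\theta_c\in[0,s_j]$. Starting with $\psi_0=-\varepsilon$, define functions on $\Omega$ recursively by
\begin{align*}
f_c(x)&=\theta_c+\min\{\varepsilon-\rho(x,c),\,-\psi_{j-1}(x)\}\qquad(c\text{ of color }j),\\
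\psi_j(x)&=\max\bigl(\{-\varepsilon\}\cup\{f_c(xa):a\in E^2,\ c\text{ of color}\le j\}\bigr),
\end{align*}
and put $g_c(x)=\max_{a\in E}f_c(xa)$. Since $f_c\le-\varepsilon$ outside $cB$, only the centers in $xE^2B$ matter for $\psi_j(x)$. Thus the maxima exist and depend continuously on the parameters. If $c$ has color $j$, then $f_c(x)-\theta_c$ depends only on parameters of centers in $x(E^2B)^M$ of color less than $j$. All these functions are Lipschitz, with a constant independent of $H$, the $s_j$ and the $\theta_c$.

Let $W_c=\{f_c\ge0\}\subset cB$. The sets $W_cE^2$ cover $\Omega$. Indeed, given $x$, take a center $c$ with $\rho(x,c)\le\varepsilon$, say of color $j$. If $\psi_{j-1}(x)<0$, then $x\in W_c$. Otherwise $x\in W_{c'}E^2$ for some $c'$.

\emph{Step 2: general position.} We claim that the $s_j$ can be chosen independently of $H$, and then the $\theta_c$, such that
\begin{equation}\label{eq:gp}
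\text{for every }x\in\Omega\text{ at most }d+1\text{ centers satisfy }g_c(x)\ge-\delta .
\end{equation}
Suppose that $d+2$ centers satisfy this inequality. They lie in $xEB$, so their colors are distinct. Let $c$ have the largest color $j$, and let $f_c(xa)\ge-\delta$ with $a\in E$. Then $\psi_{j-1}(xa)\le\theta_c+\delta\le2s_j$. As $xE\subset xaE^2$, each of the other $d+1$ centers $c'$ satisfies $-\delta\le g_{c'}(x)\le2s_j$.

So it suffices to avoid the following event for every center $b$: there are $x\in bB$, a color $j\ge2$, and centers $c_0,\dots,c_d\in bBEB$ of distinct colors less than $j$, such that $|g_{c_i}(x)|<3s_j$ for all $i$. Choose the $\theta_c$ independently and uniformly at random. Fix $j$ and one of the boundedly many tuples $(c_i)$, and cover $bB$ by $O(s_j^{-d})$ balls of radius $s_j$. If the event occurs, then $|g_{c_i}(x')|=O(s_j)$ for all $i$ at the midpoint $x'$ of one of these balls. Given the parameters of all smaller colors, $g_{c_i}(x')$ is uniformly distributed on an interval of length at least $s_{j-1}$. Hence the event has probability
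\[
\sum_{j=2}^MO\bigl(s_j^{-d}(s_j/s_{j-1})^{d+1}\bigr)=\sum_{j=2}^MO\bigl(s_j/s_{j-1}^{d+1}\bigr),
\]
with constants independent of $H$ and the $s_j$. By choosing $s_2,\dots,s_M$ in turn we make this smaller than any given $p>0$.

The event at $b$ involves only parameters of centers in $bBE(E^2B)^M$. So it shares parameters with at most $q$ other events, where $q$ is again independent of $H$ and the $s_j$. If $ep(q+1)\le1$, the Lov\'asz local lemma \cite[Chapter~5]{AS} says that any finite number of the events can be avoided simultaneously. The events are open subsets of the compact space of all parameters, so all of them can be avoided. This proves \eqref{eq:gp}.

\emph{Step 3: the map $\mu$.} By the Lipschitz bounds there is an open neighborhood $U'\subset B$ of $1$, independent of $H$, with $|g_c(xua)-g_c(xa)|\le\delta$ for all $c$, $x$, $u\in U'$ and $a\in\Delta$. If $xU'E$ meets $W_cE^2$, then $xU'\Delta E$ meets $W_c$, so $g_c(xa)\ge-\delta$ for some $a\in\Delta$. By \eqref{eq:gp} this happens for at most $|\Delta|(d+1)$ centers.

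Lift each center $c$ to $\tilde c\in G$ and let $H_c$ be generated by $H\cap\tilde cQ\tilde c^{-1}$. For $y\in G$ choose a center $c(y)$ with $Hy\in W_{c(y)}E^2$, and $h(y)\in H$ with $y\in h(y)\tilde c(y)BE^2$. We do this so that $c(y)$ is $H$-invariant and $h(y)$ is $H$-equivariant in $y$. Put
\[
\mu(y)=h(y)H_{c(y)}\in\Lambda=\coprod\nolimits_cH/H_c .
\]
If $y,y'\in xU'E$ have the same center $c$, then $\tilde c^{-1}h(y)^{-1}h(y')\tilde c\in Q$, so $\mu(y)=\mu(y')$. This gives (1). The stabilizer of $\mu(y)$ is generated by $H\cap wQw^{-1}$ for $w=h(y)\tilde c(y)\in yE^2B$. So (2) follows from \eqref{eq:eps}.
\end{proof}

Let $\fD_m$ be the class of discrete subgroups of virtually connected Lie groups of dimension at most $m$. Let $\fP_h$ be the class of virtually polycyclic groups of Hirsch length at most $h$, so that $\fP_1$ consists of the virtually cyclic groups. These classes are closed under subgroups, and $\fP_h$ is closed under overgroups of finite index.

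Let $\Gamma$ act on a compact semialgebraic set $Z$ by semialgebraic homeomorphisms. We call $Z$ a \emph{transfer space} if there are equivariant constructible sheaves $\cV^\pm$ such that $\cV=\cV^+\oplus\cV^-[-1]$ satisfies
\begin{equation}\label{eq:euler}
\sum\nolimits_i(-1)^i[H^i(Z;\cV)]=[\Z]\quad\text{in }\Sw(\Gamma).
\end{equation}
For finite $S\subset\Gamma$, an \emph{$(S,N)$-labeling} is a map $\nu$ from $Z$ to a $\Gamma$-set, with finite image and semialgebraic fibers, such that
\[
|\{s^{-1}\nu(sz):s\in S\}|\le N\quad\text{for all }z\in Z .
\]
It need not be equivariant. Its \emph{stabilizers} are the stabilizers of its values. It induces an $(S,N^k)$-labeling of the symmetric power $\Sym^kZ$, each of whose stabilizers is virtually contained in a stabilizer of $\nu$. Transfer spaces and labelings can be pulled back along group homomorphisms. We may always assume $1\in S=S^{-1}$.

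We say that a class $\fX$ of groups \emph{reduces to} $\fP_h$ if there is $N$ with the following property. For every $\Gamma\in\fX$ and every finite $S\subset\Gamma$, some transfer space of dimension at most $N$ has an $(S,N)$-labeling with stabilizers in $\fP_h$.

\begin{proposition}\label{prop:poly}
For $h\ge2$ the class $\fP_h$ reduces to $\fP_{h-1}$.
\end{proposition}

\begin{proof}
If $\Gamma\in\fP_{h-1}$, take $Z=\pt$. Otherwise let $P$ be a quotient of $\Gamma$ whose Hirsch length is minimal subject to being at least two. The preimage in $\Gamma$ of a virtually cyclic subgroup of $P$ lies in $\fP_{h-1}$. So for $S\subset P$ it suffices to find a finite transfer space for $P$ and an $(S,3h+3)$-labeling with virtually cyclic stabilizers.

Being infinite and virtually polycyclic, $P$ has a normal subgroup $\Z^k$ with $1\le k\le h$. By minimality $Q=P/\Z^k$ is virtually cyclic. Hence $H^2(Q;\R^k)=0$, and $P$ embeds discretely in $G=\R^k\rtimes Q$. The group $Q$ maps with finite kernel onto $1$, $\Z$ or $D_\infty$, whose standard Cayley graph is a point or a line. Let $E\subset Q$ be the preimage of a ball about $1$, large enough to contain the image of $S$. Then $E^3$ is covered by three left translates of $E$. Apply Proposition~\ref{prop:cover} to the closed unit ball $U\subset\R^k$. The dilations of $\R^k$ are automorphisms of $G$, so after changing the embedding of $P$ we have $S\subset U'E$. The set $S'=P\cap E^{10}U$ is finite.

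There is a finite quotient $\Phi$ of $P$ such that every subgroup which is generated by a subset of $S'$ and has hyperelementary image in $\Phi$ is virtually cyclic. Indeed, only finitely many subgroups are generated by subsets of $S'$, and each one which is not virtually cyclic contains a copy of $\Z^2$. By Mal'cev's theorem, all subgroups of $P$ are closed in the profinite topology \cite{Seg}. Applying this to the subgroups $6\Z^2$, we find $\Phi$ in which the image of each of these copies of $\Z^2$ maps onto $(\Z/6)^2$. This group is not a subquotient of a hyperelementary group.

Let $Z=\coprod_HP/H$, where $H$ runs through the preimages of the hyperelementary subgroups of $\Phi$. It is a transfer space by Theorem~\ref{thm:input}\,\eqref{it:swan}. With $\mu_H\colon G\to\Lambda_H$ as in Proposition~\ref{prop:cover}, put
\[
\nu(gH)=[g,\mu_H(g^{-1})]\in P\times_H\Lambda_H .
\]
Then $s^{-1}\nu(sgH)=[g,\mu_H(g^{-1}s^{-1})]$ takes at most $3(k+1)$ values for $s\in S$. The stabilizer of $\nu(gH)$ lies in the group generated by $gHg^{-1}\cap S'$, which is virtually cyclic.
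\end{proof}

The corresponding result for $\fD_m$ needs two lemmas of a classical kind.

\begin{lemma}\label{lem:zass}
For every compact set $E'$ of diagonal matrices in $\GL_m(\CC)$ there is a neighborhood $U$ of $1$ such that $\Gamma\cap E'U$ generates a solvable group for every discrete subgroup $\Gamma\subset\GL_m(\CC)$.
\end{lemma}

\begin{proof}
There is a neighborhood $U_0$ of $1$ whose intersection with any discrete subgroup lies in a connected nilpotent subgroup \cite[Theorem~8.16]{Rag}. Let $\Sigma$ consist of $1$, the elements of $\Gamma\cap E'U$ and their inverses. Let $A_k$ be the unital matrix algebra generated by all $w[s,t]w^{-1}$ with $s,t\in\Sigma$ and $w\in\Sigma^k$. If $U$ is small, these elements lie in $U_0$ for $k\le m^2$, and then $A_k$ is triangularizable by Lie's theorem. For some $k<m^2$ we have $A_k=A_{k+1}$. This algebra is normalized by $\Sigma$. Hence its group of units, which is solvable, contains the commutator subgroup of $\langle\Sigma\rangle$.
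\end{proof}

\begin{lemma}\label{lem:linear}
Let $G$ be a virtually connected Lie group of dimension at most $m$, and let $H\subset G$ be a closed subgroup with solvable identity component. Then some homomorphism $H\to\GL_m(\CC)$ has discrete image and virtually solvable kernel.
\end{lemma}

\begin{proof}
We use induction on $\dim G$. Let $R$ be the radical of $G^0$ and $\mathfrak s$ the Lie algebra of $G/R$. The adjoint map $G\to\Aut(\mathfrak s)$ has virtually solvable kernel. Let $H_1$ be the closure of the image of $H$.

We claim that $H_1^0$ is solvable. For this we may assume $H\subset G^0$. By Auslander's theorem \cite[Theorem~8.24]{Rag}, the closure $H'$ of the image of $H$ in $G^0/R$ has solvable identity component. Let $H''$ be the closure of the product of $H'$ and the center of $G^0/R$. All commutators of $H''$ lie in $H'$. So the commutator subgroup of $(H'')^0$ lies in $(H')^0$, and $(H'')^0$ is solvable. It covers $H_1^0$, which proves the claim.

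If $H_1$ is discrete, we are done. Otherwise its Lie algebra is nonzero and solvable, hence not an ideal of $\mathfrak s$. Its stabilizer $G_1\subset\Aut(\mathfrak s)$ thus has smaller dimension than $G$. The group $G_1$ contains $H_1$ and is real algebraic, hence virtually connected. Apply the induction hypothesis to $H_1\subset G_1$, and recall that virtually solvable groups are closed under extensions.
\end{proof}

\begin{proposition}\label{prop:lie}
For $m\ge1$ the class $\fD_m$ reduces to $\fP_m$.
\end{proposition}

\begin{proof}
Discrete solvable subgroups of a virtually connected Lie group $G$ are finitely generated \cite{HN}. This applies to their subgroups as well, so they are polycyclic. They act properly on the contractible quotient of $G$ by a maximal compact subgroup, so their Hirsch length is at most $\dim G$. It therefore suffices to obtain virtually solvable stabilizers. By Lemma~\ref{lem:linear} it suffices to do so for a discrete subgroup $\Gamma\subset\GL_m(\CC)$.

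Let $P$ be the group of upper triangular matrices, $K=\mathrm U(m)$ and $X=\GL_m(\CC)/P$. Let $E$ consist of all diagonal matrices whose entries have absolute value in $[\lambda^{-1},\lambda]$. We take $\lambda$ so large that $E$ contains the diagonal parts of all elements of the compact set $P\cap KSK$. The set $E^3$ is covered by $3^m$ translates of $E$. Take $U$ from Lemma~\ref{lem:zass} for $E'=E^{10}$, and then $U'$ and $\mu$ from Proposition~\ref{prop:cover} for $H=\Gamma$. The values of $\mu$ have solvable stabilizers, by Lemma~\ref{lem:zass} applied to the conjugates of $\Gamma$.

Conjugation by a suitable diagonal matrix $a$ contracts the entries above the diagonal so much that $a^{-1}(P\cap KSK)a$ lies in the open set $U'E$. Choose $\sigma\colon X\to K$, with finite image and semialgebraic fibers, such that each $\sigma(z)$ is close to some representative $k_z\in K$ of $z$. For $s\in S$ we have $k_z^{-1}s^{-1}k_{sz}\in P\cap KSK$. If the approximation is good enough, it follows that
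\[
s^{-1}\sigma(sz)a\in\sigma(z)a\,U'E\qquad(s\in S,\ z\in X).
\]
Hence $\nu(z)=\mu(\sigma(z)a)$ is an $(S,3^m(2m^2+1))$-labeling of $X$.

Put $k=\chi(X)=m!$ and $Z=\Sym^kX$, with the induced labeling. Let $\cV$ be the extension by zero of the constant sheaf $\Z$ on the open set of configurations of $k$ distinct points. This set has compactly supported Euler characteristic $\binom{\chi(X)}{k}=1$. Since $\GL_m(\CC)$ is connected, $\Gamma$ acts trivially on $H^*(Z;\cV)$. Thus \eqref{eq:euler} holds. All bounds depend only on $m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\noindent We first pass to groupoids, in order to treat all stabilizers of an action at once. Then we show that each reduction of the previous section gives an equivalence, and finally we compose these equivalences.

A \emph{system} is a sequence $(\cG_n,\ell_n,\cA_n)$. Here $\cG_n$ is a small groupoid and $\cA_n$ is a functor from $\cG_n$ to additive categories. The \emph{length} $\ell_n$ is a function from morphisms to $[0,\infty]$ with $\ell_n(\mathrm{id})=0$, $\ell_n(g^{-1})=\ell_n(g)$ and $\ell_n(gh)\le\ell_n(g)+\ell_n(h)$. A \emph{$\cG$-set} $T$ is a sequence of functors $T_n$ from $\cG_n$ to sets. An object of $\cB(T)$ is a sequence $X=(X_n)$ of finite formal sums of triples $(y,t,a)$ with $y\in\cG_n$, $t\in T_n(y)$ and $a\in\cA_n(y)$. We put
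\begin{equation}\label{eq:hom}
\hom(X,X')=\colim_{C,\,n_0\to\infty}\ \prod_{n\ge n_0}\ \bigoplus_{\substack{(y,t,a)\text{ in }X_n\\(y',t',a')\text{ in }X'_n}}\ \bigoplus_{\substack{g\colon y\to y',\ gt=t'\\ \ell_n(g)\le C}}\hom(ga,a').
\end{equation}
For an isometric action of $\Gamma$ on $Y$ let $\cG(\Gamma,Y)$ have object set $Y$ and, for each $g\in\Gamma$, one morphism $y\to y'$ of length $d(gy,y')$. The groupoids $\cG(\Gamma_n,Y_n)$, with the metric divided by $r_n$, give the category of the introduction.

For a functor $\cC$ from $\cG$-sets to dg categories, let $\OO_T(\cC)$ be the cofiber of $|\EE\,\cC(T^{\bullet+1})|\to\EE\,\cC(\pt)$. Like $\EE$, it commutes with filtered colimits and takes Verdier quotients to cofiber sequences. We have to prove $\OO_T(\cB)\simeq0$.

Call a system \emph{proper} if each $\cG_n$ has only finitely many morphisms of length at most $C$, for every $C$. In particular it then has finitely many objects. Let $\Sigma=(\Sigma_n)$ be a sequence of finite symmetric sets of morphisms of finite length in an arbitrary system. Let $\cG_n^\Sigma$ be the full subgroupoid on their endpoints, and put
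\[
\ell_n^\Sigma(g)=\inf\Bigl\{\sum\nolimits_i\bigl(1+\ell_n(\sigma_i)\bigr):g=\sigma_1\cdots\sigma_k,\ k\ge0,\ \sigma_i\in\Sigma_n\Bigr\}\ge\ell_n(g).
\]
This is a proper system. A morphism of $\cB(T)$ involves only finitely many $g$ for each $n$, so we have a filtered colimit
\begin{equation}\label{eq:proper}
\cB(T)=\colim_\Sigma\cB^\Sigma(T).
\end{equation}

We also need dg coefficients. Let $\cQ=(\cQ_n)$ be a sequence of functors from $\cG_n$ to dg categories. Define $\cB(T;\cQ)$ with quadruples $(y,t,a,F)$, where $F\in\cQ_n(y)$, and with $\hom(ga,a')\otimes^{\mathbf L}_{\Z}\hom(gF,F')$ as the summand in \eqref{eq:hom}. This construction is a strict functor of $T$ and of the diagram $\cA\otimes^{\mathbf L}\cQ$. It preserves quasi-equivalences, and $g\mapsto g^{-1}$ makes it commute with taking opposites. By rectification of diagrams \cite[Proposition~1.3.4.25]{Lur} it is therefore defined on homotopy coherent diagrams. A duality is a homotopy fixed point structure for taking opposites, so dualities on $\cA$ and $\cQ$ induce one on $\cB(T;\cQ)$, naturally in all variables.

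Our objects $F$ will be complexes or maps of complexes. \emph{We always restrict $\cB(T;\cQ)$ to the full subcategory of sequences of bounded amplitude.} This means that the cohomology of all complexes occurring in the sequence lies in one finite range of degrees. Our spaces will have bounded dimension, so $\DD$ and direct images preserve this condition. A sequence of perfect complexes of bounded amplitude is built from sequences of free modules in finitely many steps. Hence $\cB(T)$ generates $\cB(T;\Perf(\Z))$, and both have the same $\EE$.

In the next two lemmas $Z$ is a sequence of functors $y\mapsto Z_y$ from $\cG_n$ to compact semialgebraic sets of bounded dimension.

\begin{lemma}\label{lem:transfer}
Suppose that each $Z_y$ is a transfer space for $\Aut(y)$. Put $Z'=Z$ if $\EE=\KK$, and $Z'=\Sym^2Z$ if $\EE=\LL$. Then the identity of $\pi_*\OO_T(\cB)$ factors through $\pi_*\OO_T(\cB(-;\Cons(Z')))$.
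\end{lemma}

\begin{proof}
Let $P$ be a sequence of functors $\cG_n\to\Perf(\Z)$ of bounded amplitude. We define an endomorphism $\alpha(P)$ of $\pi_*\OO_T(\cB)$. In $K$-theory it is induced by $(y,t,a)\mapsto(y,t,a,P(y))$. In $L$-theory the same formula lets equivariant nonsingular symmetric forms act, and $\alpha(P)$ is the action of $P\otimes P^\vee$ with its trace form. In both cases $\alpha(\Z)=\mathrm{id}$.

We claim that $\alpha(P)=\alpha(P')+\alpha(P'')$ for a cofiber sequence $P'\to P\to P''$. Let $\cQ$ be the category of arrows $L\to M$ in $\Perf(\Z)$. The identity arrows and the arrows with $L=0$ define two subcategories of $\cB(-;\cQ)$ as in Theorem~\ref{thm:input}\,\eqref{it:sod}. In $K$-theory, $\OO_T(\cB(-;\cQ))$ is thus a sum of two copies of $\OO_T(\cB)$. On this sum the functors $L$, $M$ and $M/L$ induce $(1,0)$, $(1,1)$ and $(0,1)$. This proves the claim for $\KK$.

In $L$-theory give $\cQ$ the metabolic duality, which sends $L\to M$ to $(M/L)^\vee\to M^\vee$. It exchanges the two subcategories, so $\LL\,\cB(-;\cQ)\simeq0$. A form with an equivariant Lagrangian is a form in $\cQ$, and hence acts by zero. Orthogonal sums act by sums. It follows that a form $M$ with a sublagrangian $I$ acts like $I^\perp/I$, because $I^\perp$ is a Lagrangian of $M\oplus-(I^\perp/I)$. Now $I=P'\otimes(P'')^\vee$ is a sublagrangian of $P\otimes P^\vee$, and $I^\perp/I$ is the orthogonal sum of the trace forms of $P'$ and $P''$. This proves the claim for $\LL$.

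Take $P(y)=\RG(Z_y;\cV)$, where $\cV$ is chosen at one object of each component and transported to the others. The Postnikov filtration of $P$ is finite, so $\alpha(P)=\sum(-1)^i\alpha(H^iP)$. Grothendieck groups of abelian categories commute with products by Theorem~\ref{thm:input}\,\eqref{it:prod}. Therefore \eqref{eq:euler} gives $\alpha(P)=\mathrm{id}$.

In $K$-theory, $\alpha(P)$ is induced by $(y,t,a)\mapsto(y,t,a,\cV)$ followed by $\RG$, and we are done. In $L$-theory let $\pi\colon Z\times Z\to\Sym^2Z$ be the projection, $\tau$ the flip, and $F=\cV\boxtimes\DD\cV$. As $\pi_*F=\pi_*\tau^*F$, we have a pairing
\[
\RG(\pi_*F\otimes\pi_*F)\to\RG(F\otimes\tau^*F)\simeq\RG(\cV\otimes\DD\cV)^{\otimes2}\xrightarrow{\ \mathrm{ev}^{\otimes2}\ }\Z .
\]
The symmetry on the left corresponds to the exchange of the two tensor factors in the third term. So this is an equivariant symmetric form on $\pi_*F$. It is nonsingular because $\tau^*F\simeq\DD F$ and $\pi$ is proper. Its global sections are $P\otimes P^\vee$ with the trace form. Thus $(y,t,a)\mapsto(y,t,a,\pi_*F)$ gives the required factorization.
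\end{proof}

\begin{lemma}\label{lem:vanish}
Let the system be proper and fix $N$. Suppose that each $Z_y$ is partitioned into semialgebraic sets $W^1_y,\dots,W^N_y$ and has a map $f_y\colon Z_y\to T_n(y)$ with finite image and semialgebraic fibers. Suppose that for every $g\colon y\to y'$ in $\cG_n$ and every $k$
\begin{equation}\label{eq:local}
f_{y'}(gz)=gf_y(z)\quad\text{whenever }\ell_n(g)\le n,\ z\in W^k_y,\ gz\in W^k_{y'} .
\end{equation}
Then $\OO_T(\cB(-;\Cons(Z)))\simeq0$.
\end{lemma}

\begin{proof}
\emph{Step 1: filtration by dimension.} Let $\Cons_i$ consist of the complexes whose support has dimension at most $i$. Let $\cQ^i=\Cons_i/\Cons_{i-1}$, with the same objects as $\Cons_i$. For a closed semialgebraic set $D$ of dimension less than $i$ write $F_D=j_*j^*F$, where $j$ is the inclusion of the complement of $D$. The fiber of $F\to F_D$ is supported in $D$, and $\hom(F',F_D)\simeq0$ if $F'$ is supported in $D$. By \eqref{eq:quotient},
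\begin{equation}\label{eq:generic}
\hom_{\cQ^i}(F',F)\simeq\colim_D\hom(F',F_D)\simeq\colim_D\hom(j^*F',j^*F).
\end{equation}
For an object of $\cB(-;\Cons_i)$ choose such a set $D$ independently for each $n$ and each summand. This gives a filtered system of objects of bounded amplitude, indexed by a product of directed sets. Products of abelian groups are exact and distribute over filtered colimits. So \eqref{eq:quotient}, \eqref{eq:hom} and \eqref{eq:generic} show that
\[
\cB(-;\Cons_i)/\cB(-;\Cons_{i-1})\simeq\cB(-;\cQ^i).
\]
The dimensions are bounded, so it suffices to prove $\OO_T(\cB(-;\cQ^i))\simeq0$ for each $i$.

Say that $F\in\cQ^i$ is \emph{carried} by a semialgebraic set $W$ if $\dim(\supp F\setminus W)<i$. This property is preserved by $\DD$. By \eqref{eq:generic}, mapping complexes between objects carried by disjoint sets are acyclic. Moreover, given a finite semialgebraic partition of a set carrying $F$, the object $F$ is isomorphic in $\cQ^i$ to a sum of objects carried by the parts, without increase in amplitude. To see this, triangulate compatibly with $\supp F$ and the partition, and let $D$ be the $(i-1)$-skeleton. Then $j_!j^*F\to F$ is an isomorphism in $\cQ^i$, and its source splits over the open $i$-simplices.

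For a family $W=(W_y)$ of semialgebraic subsets, let $\cB_W\subset\cB(-;\cQ^i)$ be the full subcategory in which every summand $(y,t,a,F)$ has $F$ carried by $W_y$.

\emph{Step 2: one color.} We show $\OO_T(\cB_W)\simeq0$ if $W\subset W^k$ for some $k$. For a $\cG$-set $T'$ let $\cC(T')\subset\cB_W(T\times T')$ be the full subcategory in which every summand $(y,(t,t'),a,F)$ has $F$ carried by $W_y\cap f_y^{-1}(t)$. The projection $\cC(T')\to\cB_W(T')$ is essentially surjective by Step~1. On mapping complexes it is the inclusion of those summands of \eqref{eq:hom} for which $g$ also respects the $T$-coordinates. For $n\ge C$ all other summands are acyclic, because by \eqref{eq:local} the two sheaves are carried by disjoint sets. So the projection is an equivalence.

It is natural in $T'$. Hence $\OO_T(\cB_W)$ is a retract of $\OO_T(\cB_W(T\times-))$. The latter vanishes because the augmented simplicial $\cG$-set $T\times T^{\bullet+1}\to T$ has an extra degeneracy.

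\emph{Step 3: excision.} Put $W'=W^1\cup\dots\cup W^{k-1}$ and $W=W'\cup W^k$. For an integer $C$ let
\[
\partial^C_y=W^k_y\cap\bigcup\{gW'_{y'}:g\colon y'\to y,\ \ell_n(g)\le C\}.
\]
This is semialgebraic by properness. Put $\cB_\partial=\bigcup_C\cB_{\partial^C}$. Each object of $\cB_\partial$ is isomorphic to one of $\cB_{W'}$: split its sheaves according to the sets $gW'_{y'}$ and move each piece by $g^{-1}$.

For $X\in\cB_{W^k}$ let $X^C$ be its summand carried by the complement of $\partial^C$. We obtain projections $X\to X^1\to X^2\to\cdots$ with fibers in $\cB_\partial$. If $X'\in\cB_{W'}$, then the part of $\hom(X',X^C)$ with $\ell_n(g)\le C$ is acyclic. Hence $\colim_C\hom(X',X^C)\simeq0$. So in \eqref{eq:quotient} this one system computes the mapping complexes on both sides of
\[
\cB_{W^k}/\cB_\partial\longrightarrow\cB_W/\cB_{W'} .
\]
This functor is therefore fully faithful. Its image generates by Step~1. By Step~2, $\OO_T$ vanishes on $\cB_{W^k}$ and on $\cB_\partial$. Thus $\OO_T(\cB_{W'})\simeq\OO_T(\cB_W)$, and induction on $k$ finishes the proof.
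\end{proof}

\begin{proposition}\label{prop:descent}
Suppose that $\fX$ reduces to $\fP_h$. Consider a system in which all groups $\Aut(y)$ lie in $\fX$. Let $T$ be a $\cG$-set such that every $\fP_h$-subgroup of every $\Aut(y)$ fixes a point of $T_n(y)$. Then $\OO_T(\cB)\simeq0$.
\end{proposition}

\begin{proof}
By \eqref{eq:proper} we may assume that the system is proper. Let $N_0\ge2$ be a constant for the reduction and put $N=N_0^2$. Consider one component of one $\cG_n$. Choose an object $y_0$ and a morphism from it to every object. This identifies all morphism sets with $\Gamma=\Aut(y_0)$, and all sets $T_n(y)$ with $T_n(y_0)$. Let $S\subset\Gamma$ be the finite symmetric set given by the morphisms of length at most $n$.

Choose a transfer space $Z$ of dimension at most $N_0$ with an $(S^N,N_0)$-labeling whose stabilizers lie in $\fP_h$. We use it for all objects of the component. The space $Z'$ of Lemma~\ref{lem:transfer} then has an $(S^N,N)$-labeling $\nu\colon Z'\to\Lambda$, and we may assume that all stabilizers of $\Lambda$ lie in $\fP_h$. Put
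\[
\nu_k(z)=\{s^{-1}\nu(sz):s\in S^k\},\qquad0\le k\le N .
\]
These sets are nonempty, increase with $k$ and have at most $N$ elements. So there is a least $k\in\{1,\dots,N\}$ with $\nu_{k-1}(z)=\nu_k(z)$. Let $W^k$ be the semialgebraic set on which this index equals $k$. If $s\in S$ and $z,sz\in W^k$, then
\[
s^{-1}\nu_k(sz)=s^{-1}\nu_{k-1}(sz)\subset\nu_k(z),
\]
and equality follows by symmetry.

The stabilizer of a nonempty finite subset of $\Lambda$ lies in $\fP_h$. Hence there is a $\Gamma$-map from the set of these subsets to $T_n(y_0)$. Define $f$ on $W^k$ as its composite with $\nu_k$. Then \eqref{eq:local} holds, and Lemmas~\ref{lem:transfer} and~\ref{lem:vanish} give the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a class $\fX$ \emph{good} if $\OO_T(\cB)\simeq0$ for every system with automorphism groups in $\fX$ and every $\cG$-set $T$ in which all their virtually cyclic subgroups have fixed points. The class $\fP_1$ is good, since then $T\to\pt$ has a section, which gives an extra degeneracy.

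Suppose that $\fP_h$ is good, and that $\fX$ is closed under subgroups and reduces to $\fP_h$. We show that $\fX$ is good. Given a system and $T$, choose a $\cG$-set $T'$ whose stabilizers are exactly the $\fP_h$-subgroups. Consider the doubly augmented bisimplicial spectrum
\[
\EE\,\cB\bigl(T^{p+1}\times(T')^{q+1}\bigr),\qquad p,q\ge-1 .
\]
For any $\cG$-set $T''$, the functor $\cB(T''\times-)$ is the functor $\cB$ of the action groupoids of $T''$, with lengths and coefficients pulled back. The automorphism groups of that system are the stabilizers of $T''$. For fixed $p\ge-1$, the augmentation in the $q$-direction is therefore an equivalence by Proposition~\ref{prop:descent}. For fixed $q\ge0$, the augmentation in the $p$-direction is an equivalence because $\fP_h$ is good. Realizing in both directions shows that the latter also holds for $q=-1$. So $\fX$ is good.

By Proposition~\ref{prop:poly} and induction, every $\fP_h$ is good. By Proposition~\ref{prop:lie} so is every $\fD_m$, which proves the theorem.
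\end{proof}

\begin{remark}\label{rem:classical}
Take a constant sequence $(\Gamma,\pt,\cA)$ and let $O$ be the cofiber of \eqref{eq:classical}. The diagonal functor and the projections give maps
\[
\pi_*O\to\pi_*\OO_T(\cB)\to\textstyle\prod_n\pi_*O\big/\bigoplus_n\pi_*O .
\]
The composite is the diagonal, which is injective. So Theorem~\ref{thm:main} implies the Farrell--Jones conjecture with coefficients for $\Gamma$. Finite wreath products are included, because $\Gamma\wr F$ is discrete in the virtually connected Lie group $G\wr F$.
\end{remark}

\section{Consequences and limitations}

\noindent Theorem~\ref{thm:main} reduces questions about linear control to virtually cyclic groups. For torsionfree groups and regular rings these can be answered if the control space is convex. Let $\cB_0$ denote the category $\cB$ formed with $Y_n=\pt$, so that no control is imposed.

\begin{theorem}[Forgetting control]\label{thm:forget}
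In Theorem~\ref{thm:main} let all $\Gamma_n$ be torsionfree and let all $Y_n$ be $\mathrm{CAT}(0)$ spaces. Let $R$ be a commutative noetherian ring of finite global dimension, and let each $\cA_n$ be the category of finitely generated free $R$-modules, with trivial action and the standard duality. Then $\EE\,\cB(\pt)\to\EE\,\cB_0(\pt)$ is an equivalence. In particular, for all $j\in\Z$ and all scales,
\[
K_j(\cB(\pt))\cong\prod\nolimits_nK_j(R\Gamma_n)\Big/\bigoplus\nolimits_nK_j(R\Gamma_n).
\]
\end{theorem}

\noindent We begin with the case of a line. Fix index sets $I_n$. A \emph{family} consists of objects indexed by $i\in\coprod_nI_n$, with only finitely many nonzero ones for each $n$. Morphisms of families are identified if they agree for almost all $n$. Let $w_i,m_i$ be positive integers. Let $\cB(w,m)$ be the category of families of finitely generated free $\Z/w_i$-graded $R[x^{\pm1}]$-modules with homogeneous bases, where $\deg x=1$. Its morphisms are the homogeneous matrices of degree zero in which all exponents lie in $[-Cm_i,Cm_i]$ for some $C$. The involution transposes matrices and inverts $x$.

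\begin{lemma}\label{lem:line}
If $m_i\le m_i'$ for all $i$, then $\EE\,\cB(w,m)\to\EE\,\cB(w,m')$ is an equivalence.
\end{lemma}

\begin{proof}
We use the projective line, as in Quillen's proof of the fundamental theorem of $K$-theory. Work in the category of families of $\Z/w_i$-graded perfect complexes on $\mathbb P^1_R$. We omit shifts of the grading from the notation. Let $\cP$ be generated by the families of finite sums of copies of $\cO$ and $\cO(-1)$. The resolutions $\cO(-1)^k\to\cO^{k+1}\to\cO(k)$ show that $\cP$ contains all families of finite sums of sheaves $\cO(k)$ with $k\ge0$.

Let $\cS_0(m)$ be the abelian category of families of finitely generated graded $R[x]$-modules which are killed by $x^{Cm_i}$ for some $C$. We view these as sheaves supported at $0$. Let $\cT_0(m)$ be the category they generate. Define $\cT_\infty(m)$ likewise, and put $\cT(m)=\cT_0(m)\times\cT_\infty(m)$.

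Write $\Lambda_k=R[x]/x^k$. A module $M$ killed by $x^k$ is a retract of $M\otimes^{\mathbf L}_{R[x]}\Lambda_k$. The latter is a complex of finitely generated projective $\Lambda_k$-modules whose length is bounded by the global dimension of $R[x]$. As $\Lambda_k$ is the cokernel of a map $\cO\to\cO(k)$, we get $\cT(m)\subset\cP$.

Let $X$ be a family of sums of copies of $\cO$, and let $X_C$ be its twist by the divisors $Cm_i(0+\infty)$. The fibers of $X\to X_C$ lie in $\cT(m)$. Near $0$ the map $X_C\to X_{C+C'}$ is multiplication by $x^{C'm_i}$. Hence $\colim_C\hom(M,X_C)\simeq0$ for $M\in\cS_0(m)$, and similarly at $\infty$. The sections of $\cO(Cm_i(0+\infty))$ are the Laurent polynomials with exponents in $[-Cm_i,Cm_i]$, and its higher cohomology vanishes. By \eqref{eq:quotient} the families $X$ therefore span a copy of $\cB(w,m)$ in $\cP/\cT(m)$. They generate this quotient, since $\Lambda_1$ is the cokernel of $\cO(-1)\to\cO$. We obtain a cofiber sequence
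\[
\EE\,\cT(m)\to\EE\,\cP\to\EE\,\cB(w,m),
\]
natural in $m$, whose middle term does not depend on $m$.

In $L$-theory the duality on $\cP$ is the usual one, composed with $x\mapsto x^{-1}$ and reversal of the grading. It exchanges $\cT_0(m)$ and $\cT_\infty(m)$. So $\LL\,\cT(m)\simeq0$, and we are done.

For $K$-theory we show that $D^b(\cS_0(m))\to\cT_0(m)$ is fully faithful. By the effaceability criterion \cite[Proposition~3.1.16]{BBD}, it suffices that every class in $\Ext^p_{R[x]}(M,N)$, with $p>0$ and $M,N\in\cS_0(m)$, is killed by an epimorphism onto $M$ in $\cS_0(m)$. Let $M$ and $N$ be killed by $x^k$ with $k=Cm_i$, and choose epimorphisms $\Lambda_{2k}^a\to\Lambda_k^a\to M$. The group $\Ext^p_{R[x]}(\Lambda_k,N)$ vanishes for $p>1$. For $p=1$ its map to $\Ext^1_{R[x]}(\Lambda_{2k},N)$ is multiplication by $x^k$ on $N$, hence zero. So the criterion applies, and $\KK\,\cT_0(m)\simeq\KK\,\cS_0(m)$.

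By d\'evissage, the categories of finitely generated graded modules over $\Lambda_1$ and over $\Lambda_k$ have the same $K$-theory. This includes negative degrees, in which the $K$-groups of noetherian abelian categories vanish \cite{Sch}. By Theorem~\ref{thm:input}\,\eqref{it:colim} and \eqref{it:prod}, the map $\KK\,\cS_0(m)\to\KK\,\cS_0(m')$ is therefore an equivalence. The same holds at $\infty$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forget}]
The last assertion follows from the first by Theorem~\ref{thm:input}\,\eqref{it:colim} and \eqref{it:prod}. Theorem~\ref{thm:main} applies to both $\cB$ and $\cB_0$, so it suffices to compare their values on $T^{p+1}$ for $p\ge0$. Choose orbit representatives in $T^{p+1}$ and rescale the metrics. We are then dealing with a system $\coprod_{i\in I_n}\cG(V_i,Y_i)$, where $V_i=\langle t_i\rangle$ is trivial or infinite cyclic and $Y_i$ is $\mathrm{CAT}(0)$. We have to show that collapsing all $Y_i$ to points is an $\EE$-equivalence.

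Consider a proper system $\cG^\Sigma$ as in \eqref{eq:proper}, obtained from the same groups $V_i$ acting on any spaces. Let $h$ send the objects of its $i$-th component to $Y_i$. Call $h$ \emph{controlled} if $d(gh(y),h(y'))\le C\ell_n^\Sigma(g)$ for all $g\colon y\to y'$ and some $C$ independent of $n$. Such an $h$ induces a functor from $\cB^\Sigma$ to the category of our system, which moves the objects and keeps the matrices.

Any two controlled maps $h,h'$ induce the same map on $\pi_*\EE$. Indeed, interpolate between them along geodesics. By convexity of the metric, all intermediate maps are controlled with a common constant. For each $n$ there are finitely many objects, so we can choose intermediate maps $h=h_0,\dots,h_{L_n}=h'$ with consecutive ones at distance at most $1$. The functors $\bigoplus_{j<L_n}h_j$ and $\bigoplus_{j>0}h_j$ are defined, since formal sums may have any finite length. They are isomorphic, compatibly with the duality. Now cancel them in
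\[
h\oplus\bigoplus\nolimits_{j>0}h_j\cong\bigoplus\nolimits_{j<L_n}h_j\oplus h' .
\]

Together with \eqref{eq:proper} this gives a criterion. Let $Y_i\to Y_i'$ be equivariant and uniformly Lipschitz maps of $\mathrm{CAT}(0)$ spaces. Suppose that every $\cG^\Sigma$ formed from the $Y_i'$ has a controlled map to the $Y_i$. Then we get an $\EE$-equivalence. Indeed, every class over the $Y_i'$ comes from some $\cB^\Sigma$, and a class which vanishes does so in some larger $\cB^{\Sigma'}$. The controlled maps transport both back to the $Y_i$, and the composites in either order are controlled, so they induce the same maps as the inclusions.

Let $\tau(t)=\inf_yd(y,ty)$. The midpoint of $y$ and $ty$ is moved by at most $d(y,t^2y)/2$, so $\tau(t)\le\tau(t^2)/2$. Iteration and subadditivity give $d(y,t^ky)\ge|k|\tau(t)$ for all $y$ and $k$. Put $\tau_i=\tau(t_i)$. Our category is the product of the part with $\tau_i=0$ and the part with $\tau_i>0$, and we treat these separately.

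If $\tau_i=0$, any finite subset of $V_i$ moves some point of $Y_i$ by at most $1$. So the criterion applies to $Y_i\to\pt$.

If $\tau_i>0$, let $t_i$ act on $\R$ by translation by $\tau_i$, and choose $y_i$ with $d(y_i,t_iy_i)\le2\tau_i$. Then
\[
y\longmapsto\inf_{k\in\Z}\bigl(d(y,t_i^ky_i)+k\tau_i\bigr)
\]
is a finite, equivariant and $1$-Lipschitz function $Y_i\to\R$. The broken geodesic through the points $t_i^ky_i$ is an equivariant $2$-Lipschitz map back. By the criterion we may assume $Y_i=\R$. Put $(w_i,m_i)=(\lceil\tau_i\rceil,1)$ if $\tau_i\ge1$, and $(w_i,m_i)=(1,\lceil1/\tau_i\rceil)$ otherwise. Changing the metric by a factor of at most two, we may assume $\tau_i=w_i/m_i$. Move all objects into the $1$-dense invariant subset $\frac1{m_i}\Z$, and write the morphism $t_i^k$ from $a/m_i$ to $b/m_i$ as $x^{a+kw_i-b}$. This identifies our category with $\cB(w,m)$, and the uncontrolled category with $\colim_{m'}\cB(w,m')$. Lemma~\ref{lem:line} completes the argument.
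\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matrices}]
Suppose that for each $n$ there is a counterexample $(\Gamma_n,Y_n,r_n,u_n)$ to the first assertion with $C=n$. By Remark~\ref{rem:classical} the Whitehead group of $\Gamma_n$ vanishes, so $[u_n]=[\pm g_n]$ in $K_1(\Z\Gamma_n)$ for some $g_n\in\Gamma_n$. Subdivide a geodesic from a point $y$ to $g_ny$ into steps of length at most $r_n$. Permuting the division points cyclically, with a suitable orientation and sign, gives a monomial matrix $v_n$ of propagation at most $r_n$ with $[v_n]=[u_n]$.

By Theorem~\ref{thm:forget} the automorphism $(u_n\oplus v_n^{-1})_n$ is trivial in $K_1(\cB(\pt))$. After adding an identity it is thus a finite product of commutators of automorphisms of an object $X$ of $\cB(\pt)$. By the Whitehead lemma, after adding $\mathrm{id}_X$ it is a finite product of automorphisms which are elementary for the decomposition $X\oplus X$. Hence there is $c$ such that, for almost all $n$, a stabilization of $u_n\oplus v_n^{-1}$ is a product of $c$ block elementary matrices of propagation at most $cr_n$. Multiplying on the left by $I\oplus v_n\oplus I$ gives a contradiction for large $n$.

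For the second assertion let $Y$ be the symmetric space and take $y_1=\dots=y_k=y_0$. By cocompactness each additional point $y_i$ is within a fixed distance of some $\gamma_iy_0$. Conjugate the factorization by $\operatorname{diag}(1,\dots,1,\gamma_{k+1},\dots,\gamma_{k+l})$. This fixes $u\oplus I_l$ and moves all points into a fixed ball about $y_0$. The claim follows because the orbit map $\Gamma\to Y$ is a quasi-isometry.
\end{proof}

\begin{remark}\label{rem:sharp}
The bound on the dimension in Theorem~\ref{thm:main} cannot be dropped. Take $\Gamma_n=\Z^{4n}\subset\R^{4n}$, $Y_n=\pt$ and coefficients in $\Z$. The Shaneson splitting identifies $L_0(\Z\Gamma_n)$ with $H_0(B\Gamma_n;\LL(\Z))$. Choose quadratic forms whose classes have nonzero component in $H_{4n}(B\Gamma_n;L_{-4n}(\Z))\cong\Z$. Together they define an element of $\pi_0\LL\,\cB(\pt)$.

If this element were in the image of assembly, it would come from the $p$-skeleton for some $p$. For almost all $n$ the $n$-th class would then come from the $p$-skeleton of $|T_n^{\bullet+1}|$. The stabilizers are trivial or infinite cyclic. So the equivariant homology of this skeleton is the $\LL(\Z)$-homology of its Borel construction, which has the homotopy type of a complex of dimension at most $p+1$. This is impossible for $4n>p+1$.
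\end{remark}

\begin{remark}
Theorem~\ref{thm:main} holds for the word metric of every lattice, but the proof of Theorem~\ref{thm:forget} uses convexity. For a non-cocompact lattice, such as a torsionfree congruence subgroup of $\mathrm{SL}_3(\Z)$, Corollary~\ref{cor:matrices} measures propagation in the symmetric space, and the additional points may lie deep in the cusps. We have not proved its word length version for these groups.
\end{remark}

\end{document}
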